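# Bounded homomorphisms of Fourier algebras: counterexamples for amenable groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct amenable groups, both discrete and compact, whose Fourier algebras have Hilbert space representations of norm at most $1+\varepsilon$ that are not completely bounded. This answers two questions of Choi and Samei. We also disprove, for compact groups and for discrete amenable groups, Spronk's conjecture that every homomorphism $A(G)\to B(H)$ comes from a mixed piecewise affine map. The constructions adapt Stokke's fusion of compatible maps along a chain of projections. The main new estimate is a Leinert inequality for random elements of $SL_2(\mathbb F_p)$, valid in all nontrivial irreducible representations at once. It implies that random Cayley graphs of these groups, of fixed degree, are within an absolute constant factor of the Ramanujan bound.

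## 1. Introduction

Let $G$ be a locally compact group. The Fourier–Stieltjes algebra $B(G)$ consists of the coefficients $u(g)=\langle\pi(g)\xi,\eta\rangle$ of continuous unitary representations, with norm $\min\|\xi\|\|\eta\|$. The Fourier algebra $A(G)$ consists of the coefficients of the left regular representation $\lambda$. It is the predual of the group von Neumann algebra $VN(G)$ [Ey].

Completely bounded homomorphisms on $A(G)$ are well understood when $G$ is amenable. We settle two problems about homomorphisms that are only bounded.

### The similarity problem

Brannan and Samei [BS] proved that every completely bounded Hilbert space representation of $A(G)$ is similar to a $*$-representation when $G$ is a SIN group, for example compact or discrete. Lee, Samei and Spronk [LSS] extended this to further groups.

Choi and Samei [CS] constructed bounded representations that are not completely bounded when $G$ contains a discrete nonabelian free subgroup. Their proof uses Leinert's inequality [Le] and depends on nonamenability. They asked the following [CS, §3.3].

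1. Is there $C>1$ such that, for discrete $G$, every representation of $A(G)$ of norm at most $C$ is completely bounded? This holds for $C=1$.
2. If $G$ is amenable, is every bounded representation of $A(G)$ completely bounded? What if $G$ is also discrete?

All the answers are negative.

**Theorem A.** *Let $G$ be a locally compact group containing a copy of $SL_2(\mathbb F_p)$ for infinitely many primes $p$. For every $\varepsilon>0$ there is a homomorphism $\theta:A(G)\to\mathcal B(\ell^2)$ with $\|\theta\|\le1+\varepsilon$ that is not completely bounded and is not similar to a $*$-representation.*

This applies to the locally finite group $\bigoplus_pSL_2(\mathbb F_p)$, the finitely generated amenable group $\mathrm{Sym}_{\rm fin}(\mathbb Z)\rtimes\mathbb Z$, and the compact connected group $\prod_nSU(n)$.

### The homomorphism problem

Every homomorphism $A(G)\to B(H)$ equals $j_\alpha$ for a unique continuous map $\alpha:Y\to G$ on an open set $Y\subseteq H$. Here $j_\alpha u=u\circ\alpha$ on $Y$, and $j_\alpha u=0$ elsewhere.

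A map $\gamma$ on a coset is *affine* if $\gamma(xy^{-1}z)=\gamma(x)\gamma(y)^{-1}\gamma(z)$. It is *anti-affine* if $\gamma(xy^{-1}z)=\gamma(z)\gamma(y)^{-1}\gamma(x)$. The map $\alpha$ is *mixed piecewise affine* if $Y$ is a finite disjoint union of sets
$$C\setminus(C_1\cup\dots\cup C_s),\qquad C,C_1,\dots,C_s\text{ open cosets},$$
on each of which $\alpha$ is the restriction of an affine or anti-affine map. It is *piecewise affine* if only affine maps are needed.

The best known results are these.

- All homomorphisms come from piecewise affine maps when $G$ and $H$ are abelian (Cohen [Co]), and more generally when $G$ is virtually abelian (Host [Ho]).
- The same holds for completely bounded homomorphisms when $G$ is amenable (Ilie–Spronk [IS]; see also Daws [Da]). It fails when $G$ contains a discrete nonabelian free group [IS].
- Contractive homomorphisms come from affine or anti-affine maps (Pham [Ph]).

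Spronk [Sp, Conjecture 4.8] conjectured that mixed piecewise affine maps account for all homomorphisms. Because of the free group examples, the case of interest is amenable $G$. The homomorphism problem is described as open in the recent paper [SST]. We disprove the conjecture in two ways.

**Theorem B.** *There is a compact group $G=\prod_{m\ge1}SL_2(\mathbb F_{p_m})$ with the following property. Let $H$ be an infinite metrizable profinite group, or a countably infinite residually finite discrete group such as $\mathbb Z$. Then there is a continuous injection $\alpha:H\to G$ such that*

1. *$j_\alpha:A(G)\to B(H)$ is a homomorphism of norm at most $15$;*
2. *the elements $\alpha(h)$, $h\in H$, freely generate a free group.*

*In particular, $\alpha$ is not mixed piecewise affine, even if arbitrary subsets are allowed as the finitely many pieces.*

For the second example, let $\Gamma=\{\pm e_{i_1}\cdots e_{i_k}:k\ge0,\ i_1<\dots<i_k\}$ be the infinite Clifford group, where $e_i^2=1$ and $e_ie_j=-e_je_i$ for $i\ne j$. It is discrete, locally finite and nilpotent of class two.

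**Theorem C.** *Let $\sigma:\Gamma\to\Gamma$ interchange $e_i$ and $-e_i$ for every $i$ and fix all other elements. Then $j_\sigma$ is an automorphism of $A(\Gamma)$ of norm at most $5$, and $\sigma$ is not mixed piecewise affine.*

### The main estimate

Theorems A and B rest on the following result.

**Theorem D.** *Fix $n,D\ge1$, and let $g_1,\dots,g_n$ be independent uniform elements of $SL_2(\mathbb F_p)$. With probability tending to $1$ as the prime $p\to\infty$,*
$$\Big\|\sum_{i=1}^nB_i\otimes\pi(g_i)\Big\|\le15\Big(\sum_{i=1}^n\|B_i\|^2\Big)^{1/2}\tag{1}$$
*for all nontrivial irreducible unitary representations $\pi$ and all $B_1,\dots,B_n\in M_D(\mathbb C)$.*

In particular, every nontrivial eigenvalue of the $2n$-regular Cayley graph has absolute value at most $30\sqrt n$. The Ramanujan bound is $2\sqrt{2n-1}$.

Bourgain and Gamburd [BG] proved that these graphs are expanders for fixed $n\ge2$. Rivin and Sardari [RS] bounded the number of exceptional eigenvalues and gave numerical evidence for an optimal gap. Brailovskaya and van Handel [BH] obtained the optimal asymptotic bound when $n\gg(\log p)^4$. To my knowledge, a bound $C\sqrt n$ with an absolute constant was not known for fixed $n$. Our applications need this order of magnitude for all coefficients simultaneously.

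### Method

Stokke [St, Theorem 4.15] takes a chain of projections $p_1\ge\dots\ge p_n$ in the spectrum of $B(G)$, and fuses group homomorphisms $\beta_i$ satisfying $\beta_{i+1}=p_{i+1}\beta_i$. The adjoint of the resulting algebra homomorphism is block diagonal for the projections $p_i-p_{i+1}$. Thus the length of the chain costs nothing in norm. He uses this to describe completely positive and completely contractive homomorphisms of $B(G)$. He quotes Spronk's conjecture in a remark, but studies neither of our problems.

We apply this idea to the projections attached to compact normal subgroups, and we do not require the $\beta_i$ to be homomorphisms. Each $\beta_i$ has to be controlled on only one block. On that block an $\ell^2$ estimate can replace algebraic structure, and Theorem D supplies such estimates.

## 2. Fusion along a chain of projections

Let $K_0\supseteq K_1\supseteq\cdots$ be compact normal subgroups of $G$ with trivial intersection. Put $z_m=\int_{K_m}\lambda(k)\,dk$, using normalized Haar measure, and $z_{-1}=0$. These are central projections of $VN(G)$ increasing strongly to $1$. Hence
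$$A(G)=\ell^1\text{-}\bigoplus_{m\ge0}A_m,\qquad A_m=(z_m-z_{m-1})\cdot A(G).$$
Functions in $A_m$ are constant on cosets of $K_m$, so we regard them as functions on $G/K_m$.

Call continuous maps $\beta_m:H\to G/K_m$ *compatible* if $\beta_m$ reduces to $\beta_{m-1}$ modulo $K_{m-1}$. If $gK_m$ is identified with $z_m\lambda(g)$, this is Stokke's relation $\beta_{m-1}=z_{m-1}\beta_m$. Since $G=\varprojlim G/K_m$, there is a unique continuous $\alpha:H\to G$ reducing to every $\beta_m$. We call it their *fusion*.

**Lemma 1.** *If $u\circ\beta_m\in B(H)$ and $\|u\circ\beta_m\|_{B(H)}\le C\|u\|$ for all $m$ and all $u\in A_m$, then $j_\alpha:A(G)\to B(H)$ has norm at most $C$.*

*Proof.* Write $u=\sum u_m$ with $u_m\in A_m$ and $\sum\|u_m\|=\|u\|$. Then $u\circ\alpha=\sum u_m\circ\beta_m$ pointwise. The series converges absolutely in $B(H)$, with sum of norms at most $C\|u\|$. ∎

We shall combine this with the inequality
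$$\|v\|_{A(F)}\le\|v\|_{\ell^2(F)}\tag{2}$$
for a discrete group $F$ with counting measure. It holds because $v(x)=\langle\lambda(x)\delta_e,\bar v\rangle$.

## 3. Proof of Theorem D

Write $Q=SL_2(\mathbb F_p)$, with $p\ge5$ and $p>n$. We use the following classical facts.

- The group $Q$ has $p+4$ irreducible representations.
- A nontrivial one has dimension $d$ with $(p-1)/2\le d\le p+1$.
- If $g\ne\pm I$, its centralizer has order at most $2p$. By column orthogonality, $|\chi(g)|\le\sqrt{2p}$ for every irreducible character $\chi$.

A moment estimate will show that only a small proportion of singular values are large. We then add the summands in (1) one at a time, and show that the expected number of large singular values decays rapidly with their size.

### 3.1. Short words

The following is a standard girth argument; compare [GHSSV].

**Lemma 2.** *If $w$ is a nontrivial reduced word in $n$ letters, of length $|w|<p$, then*
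$$\mathbb P\big(w(g_1,\dots,g_n)=\pm I\big)\le(3|w|+n)/p.$$

*Proof.* Let $E_{ij}$ be the $2\times2$ matrix units, and put
$$\Phi(x,y,z)=(I+xE_{12})(I+yE_{21})(I+zE_{12}).$$
The map $\Phi:\mathbb F_p^3\to Q$ is injective on $\{y\ne0\}$, and $|Q|<p^3$. So the image of the uniform distribution is within $1/p$ of uniform in total variation. At a cost of $n/p$, we may take $g_i=\Phi(x_i,y_i,z_i)$ with independent uniform coordinates. The entries of $w$ are then polynomials of degree at most $3|w|$.

This polynomial matrix is not scalar. To see this, substitute $(x_i,y_i,z_i)=(i,y,-i)$. Then
$$g_i^m=I+myN_i,\qquad N_i=(I+iE_{12})E_{21}(I-iE_{12}).$$
Write $w=g_{i_1}^{m_1}\cdots g_{i_r}^{m_r}$, with consecutive indices distinct and $0<|m_j|<p$. The coefficient of $y^r$ is $m_1\cdots m_rN_{i_1}\cdots N_{i_r}$. It has rank one, because $E_{21}(I+sE_{12})E_{21}=sE_{21}$.

Thus one of the polynomials $w_{12}$, $w_{21}$, $w_{11}-w_{22}$ is nonzero. By the Schwartz–Zippel lemma, it vanishes with probability at most $3|w|/p$. ∎

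For $k\ge1$ put
$$l_k=\Big\lfloor\frac{\log p}{3\log(k+1)}\Big\rfloor.$$
For $S\subseteq\{1,\dots,n\}$ of size $k\ge1$, consider the alternating words
$$g_{i_1}g_{i_2}^{-1}\cdots g_{i_{2l_k-1}}g_{i_{2l_k}}^{-1},\qquad i_j\in S.$$
Let $\Omega(S)$ be the event that every such word which is nontrivial in the free group has value different from $\pm I$. Let $\Omega=\bigcap_S\Omega(S)$.

For each $S$ there are $k^{2l_k}\le p^{2/3}$ words, each of length at most $\log p$. Lemma 2 gives
$$\mathbb P(\Omega^c)\le2^np^{-1/3}(3\log p+n)\longrightarrow0.\tag{3}$$

### 3.2. Adding one summand

For a Hermitian matrix $X$, let $N(X,t)$ be the number of eigenvalues greater than $t$, counted with multiplicity. Traces and Hilbert–Schmidt norms are unnormalized.

**Lemma 3.** *Let $X,Y$ be Hermitian matrices with $\|Y\|\le a$. Let $t\in\mathbb R$ and $\varepsilon>0$, and put*
$$P=1_{(t-a,\infty)}(X),\qquad R=1_{(t-a-1,\infty)}(X).$$
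*Then*
$$N(X+Y,\ t+a^2+\varepsilon)\le N(X,t)+2\varepsilon^{-2}\|PYR\|_{HS}^2.$$

*Proof.* Put $M=R-P$, $L=I-R$ and $Z=PYP+PYM+MYP$. Then
$$N(Z,\varepsilon)\le\varepsilon^{-2}\|Z\|_{HS}^2\le2\varepsilon^{-2}\|PYR\|_{HS}^2.$$
Let $\mathcal V$ be the intersection of the ranges of $1_{(-\infty,t]}(X)$ and $1_{(-\infty,\varepsilon]}(Z)$. Its codimension is at most $N(X,t)+N(Z,\varepsilon)$.

For a unit vector $\xi\in\mathcal V$,
$$\langle X\xi,\xi\rangle\le t\|P\xi\|^2+(t-a)\|M\xi\|^2+(t-a-1)\|L\xi\|^2.$$
Since $Y=Z+(M+L)Y(M+L)+PYL+LYP$, also
$$\langle Y\xi,\xi\rangle\le\varepsilon+a\|M\xi\|^2+a\|L\xi\|^2+2a\|L\xi\|.$$
Adding the two inequalities gives
$$\langle(X+Y)\xi,\xi\rangle\le t+\varepsilon+2a\|L\xi\|-\|L\xi\|^2\le t+\varepsilon+a^2.$$
The min–max principle finishes the proof. ∎

**Lemma 4.** *Let $\pi$ be an irreducible representation of $Q$ of dimension $d$, and let $g\in Q$ be uniform. Let $B\in M_r(\mathbb C)$ satisfy $\|B\|\le1$, and let $P,R$ be fixed orthogonal projections on $\mathbb C^r\otimes\mathbb C^d$. If $W=B\otimes\pi(g)$, then*
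$$\mathbb E\|P(W+W^*)R\|_{HS}^2\le\frac4d\operatorname{Tr}P\operatorname{Tr}R.$$

*Proof.* By Schur's lemma,
$$\mathbb E\,(I\otimes\pi(g))R(I\otimes\pi(g))^*=d^{-1}R_0\otimes I,$$
where $R_0$ is the partial trace of $R$. As $R_0\ge0$ has trace $\operatorname{Tr}R$, we get $\mathbb E\,WRW^*\le d^{-1}(\operatorname{Tr}R)I$. Hence
$$\mathbb E\|PWR\|_{HS}^2=\mathbb E\operatorname{Tr}(PWRW^*)\le d^{-1}\operatorname{Tr}P\operatorname{Tr}R.$$
The same bound holds for $W^*=B^*\otimes\pi(g^{-1})$. Now use $\|S+T\|_{HS}^2\le2\|S\|_{HS}^2+2\|T\|_{HS}^2$. ∎

### 3.3. One representation and one tuple of coefficients

**Proposition 5.** *Fix a nontrivial irreducible representation $\pi$ and matrices $B_i\in M_D(\mathbb C)$ with $\sum\|B_i\|^2\le1$. Then*
$$\mathbb P\Big(\Omega\text{ holds and }\Big\|\sum_iB_i\otimes\pi(g_i)\Big\|>14\Big)\le c\,p^{-2},$$
*where $c$ depends only on $n$ and $D$.*

*Proof.* Put $a_i=\|B_i\|$ and $d=\dim\pi$. The event $\Omega$ is invariant under relabelling, so we may assume $a_1\ge\dots\ge a_n$. Then $a_k\le k^{-1/2}$. For $0\le k\le n$ put
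$$T_k=\sum_{i\le k}B_i\otimes\pi(g_i),\qquad X_k=\begin{pmatrix}0&T_k\\T_k^*&0\end{pmatrix},\qquad\Omega_k=\bigcap_{j=1}^k\Omega(\{1,\dots,j\}).$$
Both $X_k$ and $\Omega_k$ depend only on $g_1,\dots,g_k$. For $t>0$, the number $N(X_k,t)$ counts the singular values of $T_k$ greater than $t$.

*Step 1: a density bound.* We claim that for $0\le k<n$,
$$N(X_k,7)\le37D\,p^{1-a_{k+1}}\quad\text{on }\Omega_k.\tag{4}$$
This is trivial for $k=0$. For $k\ge1$ put $l=l_k$, and expand $\operatorname{Tr}(T_kT_k^*)^l$ as a sum over alternating words $w$. The term with indices $i_1,\dots,i_{2l}$ has absolute value at most
$$D\,a_{i_1}\cdots a_{i_{2l}}\,|\chi_\pi(w)|.$$

A word that is trivial in the free group cancels along a noncrossing pairing of its positions, and paired positions have equal indices. There are at most $4^l$ such pairings. For each of them, the weights $a_{i_1}\cdots a_{i_{2l}}$ sum to at most $(\sum a_i^2)^l\le1$.

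The other words have total weight at most $(\sum_{i\le k}a_i)^{2l}\le k^l\le p^{1/3}$. On $\Omega_k$ they satisfy $|\chi_\pi(w)|\le\sqrt{2p}$. Therefore
$$\operatorname{Tr}(T_kT_k^*)^l\le D\big((p+1)4^l+p^{1/3}\sqrt{2p}\big)\le3Dp\,4^l.$$
It follows that
$$N(X_k,7)\le3Dp\,(4/49)^l\le37D\,p^{1-b},\qquad b=\frac{\log(49/4)}{3\log(k+1)}.$$
Since $\log s\le(2/e)\sqrt s$ and $\log(49/4)>6/e$, we have $b\ge(k+1)^{-1/2}\ge a_{k+1}$. This proves (4).

*Step 2: amplification.* For $x\in\mathbb R$ put
$$t_k=9+\sum_{i\le k}a_i^2+\frac kn,\qquad F_k(x)=\mathbb E\big[1_{\Omega_k}N(X_k,t_k+x)\big].$$
We prove by induction on $k$ that
$$F_k(x)\le c_k\,p^{1-x}\quad\text{for all }x\in\mathbb R,\qquad c_k=3D(1+888n^2D)^k.\tag{5}$$
For $x\le0$ this holds because $X_k$ has size $2Dd\le3Dp$. For $k=0$ and $x>0$ the left side is zero.

Let $k\ge1$ and $x>0$. Apply Lemma 3 with
$$X=X_{k-1},\quad Y=X_k-X_{k-1},\quad a=a_k,\quad t=t_{k-1}+x,\quad\varepsilon=1/n.$$
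Then $t+a^2+\varepsilon=t_k+x$. The projections $P,R$ depend only on $g_1,\dots,g_{k-1}$, and
$$\operatorname{Tr}P=N(X_{k-1},\,t_{k-1}+x-a_k).$$
Since $t-a_k-1\ge7$ and $d\ge p/3$, the bound (4) gives
$$d^{-1}\operatorname{Tr}R\le111D\,p^{-a_k}\quad\text{on }\Omega_{k-1}.$$

We have $Y=W+W^*$ with $W=(E_{12}\otimes B_k)\otimes\pi(g_k)$. Bound $1_{\Omega_k}$ by $1_{\Omega_{k-1}}$, and apply Lemma 4 conditionally on $g_1,\dots,g_{k-1}$. This gives
$$F_k(x)\le F_{k-1}(x)+888n^2D\,p^{-a_k}F_{k-1}(x-a_k).$$
By the induction hypothesis, the right side is at most $c_{k-1}(1+888n^2D)p^{1-x}$. This proves (5).

Finally, $t_n\le11$ and $\Omega\subseteq\Omega_n$. So the probability in the proposition is at most $F_n(3)\le c_np^{-2}$. ∎

### 3.4. Conclusion

Give $M_D(\mathbb C)^n$ the norm $(\sum\|B_i\|^2)^{1/2}$. Fix a finite $1/15$-net $\mathcal N$ in its unit ball, independent of $p$. By Proposition 5, outside an event of probability at most
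$$\mathbb P(\Omega^c)+|\mathcal N|(p+4)c\,p^{-2},$$
the bound $14$ holds at every point of $\mathcal N$ and for every nontrivial irreducible $\pi$. By (3), this probability tends to zero.

Outside that event, the norm $\kappa$ of the linear map $(B_i)\mapsto\sum B_i\otimes\pi(g_i)$ satisfies $\kappa\le14+\kappa/15$. Thus $\kappa\le15$, and Theorem D is proved. ∎

We use the theorem in dual form. Suppose (1) holds. Let $V_1,\dots,V_n$ be unitary matrices of a common size at most $D$, and let $\pi$ be any unitary representation of $Q$ without nonzero invariant vectors. Then
$$\Big(\sum_{i=1}^n\big|\langle(V_i\otimes\pi(g_i))\xi,\eta\rangle\big|^2\Big)^{1/2}\le15\|\xi\|\|\eta\|.\tag{6}$$
Indeed, (1) passes to direct sums of nontrivial irreducible representations. Apply it to $B_i=b_iV_i$, padded with zeros if necessary, and take the supremum over $\sum|b_i|^2\le1$.

## 4. Proof of Theorem A

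Fix $n$. By Theorem D and Lemma 2, there are a finite subgroup $Q\cong SL_2(\mathbb F_p)$ of $G$ and distinct $g_1,\dots,g_n\in Q$ satisfying (1) with $D=1$.

Let $\mathbf 1\in\mathbb C^n$ be the all-ones column vector, and put $S=n^{-1/2}\mathbf 1\mathbf 1^{T}$. For $u\in A(G)$ define
$$\Lambda(u)=\operatorname{diag}(u(g_1),\dots,u(g_n)),\qquad\partial(u)=\Lambda(u)S-S\Lambda(u)=\Big[\frac{u(g_i)-u(g_j)}{\sqrt n}\Big]_{i,j}.$$
Then $\Lambda$ is a contractive homomorphism, and $\partial(uv)=\Lambda(u)\partial(v)+\partial(u)\Lambda(v)$.

*The norm of $\partial$.* We use the two blocks of the chain $z\le1$, where $z=|Q|^{-1}\sum_{q\in Q}\lambda(q)$. Write $u=\langle\lambda(\cdot)\xi,\eta\rangle$ with $\|\xi\|\|\eta\|=\|u\|$. Then
$$u(g_i)=\langle z\xi,\eta\rangle+v_i,\qquad v_i=\langle\lambda(g_i)(1-z)\xi,(1-z)\eta\rangle.$$
The first term is independent of $i$ and contributes nothing to $\partial(u)$. The range of $1-z$ has no nonzero $Q$-invariant vectors, so (6) gives $\|v\|_2\le15\|u\|$. Since $\partial(u)=n^{-1/2}(v\mathbf 1^T-\mathbf 1v^T)$, we obtain
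$$\|\partial\|\le30.$$

*The completely bounded norm of $\partial$.* Under the isometry $CB(A(G),M_n)=M_n(VN(G))$, the map $\partial$ corresponds to the matrix
$$\big[n^{-1/2}(\lambda(g_i)-\lambda(g_j))\big]_{i,j}.$$
The restriction of $\lambda$ to $Q$ is a multiple of the regular representation of $Q$. We may therefore compute the norm on $\ell^2(Q)^n$.

Apply the matrix to the unit vector $n^{-1/2}(\delta_e,\dots,\delta_e)$. The $i$th entry of the image is $\delta_{g_i}-\frac1n\sum_j\delta_{g_j}$, which has squared norm $1-1/n$. Hence
$$\|\partial\|_{cb}\ge\sqrt{n-1}.$$

*The representation.* We use the standard passage from a derivation to a triangular representation (see [Pi]). Put
$$\theta_n(u)=\begin{pmatrix}\Lambda(u)&\frac{\varepsilon}{30}\partial(u)\\0&\Lambda(u)\end{pmatrix}.$$
This is a homomorphism with $\|\theta_n\|\le1+\varepsilon$ and $\|\theta_n\|_{cb}\ge\varepsilon\sqrt{n-1}/30$. So $\theta=\bigoplus_n\theta_n$ has norm at most $1+\varepsilon$ and is not completely bounded.

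Every $*$-representation of $A(G)$ extends to $C_0(G)$ and is completely bounded [BS; CS, proof of Theorem 1]. Thus $\theta$ is not similar to one. ∎

## 5. Proof of Theorem B

*The group.* We choose $Q_m=SL_2(\mathbb F_{p_m})$ inductively. Write $G_m=Q_1\times\dots\times Q_m$, with $G_0$ trivial. By Theorem D and Lemma 2, for large $p_m$ there are $g_{m,1},\dots,g_{m,m}\in Q_m$ such that:

- (a) inequality (1) holds with $n=m$ and $D=|G_{m-1}|$;
- (b) no nontrivial reduced word of length at most $m$ in these elements equals the identity.

Let $G=\prod_mQ_m$ and $K_m=\prod_{j>m}Q_j$, so that $G/K_m=G_m$.

*The compatible system.* The group $H$ has open normal subgroups $H=H_1\supseteq H_2\supseteq\cdots$ of finite index with trivial intersection. By repeating terms, we may assume $[H:H_m]\le m$. Choose injections $\iota_m:H/H_m\to\{1,\dots,m\}$, and define
$$\beta_m(h)=\big(g_{j,\iota_j(hH_j)}\big)_{1\le j\le m}\in G_m.$$
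These maps are continuous and compatible, and $\beta_m$ factors through $H/H_m$. Their fusion is $\alpha(h)=(g_{j,\iota_j(hH_j)})_{j\ge1}$.

*Boundedness.* We check the hypothesis of Lemma 1 with $C=15$. The block $A_0$ consists of the constants, for which it is clear.

For $m\ge1$, the irreducible representations in the $m$th block are the $\rho\otimes\pi$, where $\rho$ is an irreducible representation of $G_{m-1}$ and $\pi$ is a nontrivial irreducible representation of $Q_m$. Each element of $A_m$ is a finite sum of coefficients of these representations, with $\sum\|\xi\|\|\eta\|$ equal to its norm. So it suffices to treat
$$u=\langle(\rho\otimes\pi)(\cdot)\xi,\eta\rangle.$$

For $x\in H/H_m$ put $V_{\iota_m(x)}=\rho(\beta_{m-1}(x))$, and take the remaining $V_i$ to be the identity. Then
$$u(\beta_m(x))=\big\langle\big(V_{\iota_m(x)}\otimes\pi(g_{m,\iota_m(x)})\big)\xi,\eta\big\rangle.$$
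Since $\dim\rho\le|G_{m-1}|$, property (a) allows us to apply (6). Together with (2), it gives
$$\|u\circ\beta_m\|_{B(H)}\le\|u\circ\beta_m\|_{A(H/H_m)}\le\|u\circ\beta_m\|_{\ell^2(H/H_m)}\le15\|\xi\|\|\eta\|.$$
By Lemma 1, $\|j_\alpha\|\le15$.

*Freeness.* Let $h_1,\dots,h_r\in H$ be distinct, and let $w$ be a nontrivial reduced word in $r$ letters. Choose $m\ge|w|$ so that the cosets $h_iH_m$ are distinct. By (b), the $m$th coordinate of $w(\alpha(h_1),\dots,\alpha(h_r))$ is not the identity. Hence $\alpha$ is injective and its values freely generate a free group.

*Failure of the conjecture.* Suppose $H$ is partitioned into $r$ sets, on each of which $\alpha$ is the restriction of an affine or anti-affine map. Fix $r+1$ distinct elements of $H$. For each $b\in H$, two of them, say $a\ne a'$, have $ab$ and $a'b$ in the same piece. As $H$ is infinite, there are $b\ne b'$ giving the same pair and the same piece. That piece contains
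$$x=ab,\qquad y=a'b,\qquad z=a'b',\qquad xy^{-1}z=ab'.$$
So $\alpha(ab')$ equals $\alpha(x)\alpha(y)^{-1}\alpha(z)$ or $\alpha(z)\alpha(y)^{-1}\alpha(x)$. Since $x\ne y$ and $y\ne z$, both are reduced words of length three in the free generators. This is a contradiction. ∎

## 6. Proof of Theorem C

*Boundedness.* Use the chain $K_0=\{\pm1\}\supset K_1=\{1\}$, so that $A(\Gamma)=A_0\oplus_1A_1$. The map $\sigma$ reduces modulo $K_0$ to the quotient homomorphism, so $j_\sigma$ is the identity on $A_0$.

An element of $A_1$ has the form $u=\langle\pi(\cdot)\xi,\eta\rangle$, with $\pi(-1)=-I$ and $\|\xi\|\|\eta\|=\|u\|$. The operators $\pi(e_i)$ are anticommuting self-adjoint unitaries. For a finite sum $T=\sum b_i\pi(e_i)$, this gives the familiar identity
$$T^*T+TT^*=2\sum|b_i|^2I.$$
Hence $\|T\|\le\sqrt2\|b\|_2$, and by duality $\sum_i|u(e_i)|^2\le2\|u\|^2$.

Let $E=\{\pm e_i:i\ge1\}$. Since $u(-x)=-u(x)$, we have
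$$u\circ\sigma=u-2u1_E,\qquad\|u1_E\|_{\ell^2(\Gamma)}\le2\|u\|.$$
By (2), $u\circ\sigma\in A(\Gamma)$ and $\|u\circ\sigma\|\le5\|u\|$. So $j_\sigma$ maps $A(\Gamma)$ into itself with norm at most $5$. It is an automorphism because $\sigma^2=\mathrm{id}$.

*Failure of the conjecture.* Suppose $\sigma$ is mixed piecewise affine. Some piece $Y=C\setminus(C_1\cup\dots\cup C_s)$ contains $e_i$ for all $i$ in an infinite set $J$. Let $\gamma$ be an affine or anti-affine map extending $\sigma|_Y$. For $i_1<\dots<i_5$ in $J$, consider
$$w=e_{i_1}e_{i_2}e_{i_3}e_{i_4}e_{i_5}=e_{i_1}e_{i_2}^{-1}e_{i_3}e_{i_4}^{-1}e_{i_5}.$$
This element lies in $C$ and in the domain of $\gamma$, since both are cosets.

Reversing five anticommuting factors multiplies their product by $(-1)^{10}=1$. As $\gamma(e_i)=-e_i$ for $i\in J$, we get $\gamma(w)=-w$ in both the affine and the anti-affine case. But $\sigma(w)=w$. Hence $w\notin Y$, so $w$ lies in some $C_t$.

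By Ramsey's theorem, there are nine indices in $J$ all of whose increasing fivefold products lie in the same coset $C_t$. Relabel them $1,\dots,9$ in increasing order. The set $K=C_tC_t^{-1}$ is a subgroup with $KC_t=C_t$. For distinct $i,j\in\{5,\dots,9\}$ it contains
$$(e_1e_2e_3e_4e_i)(e_1e_2e_3e_4e_j)^{-1}=e_ie_j.$$
Therefore
$$e_9=(e_8e_7)(e_6e_5)(e_5e_6e_7e_8e_9)\in C_t.$$
This contradicts $e_9\in Y$. ∎

**Scope.** The groups $H$ in our counterexamples to Spronk's conjecture are totally disconnected. We do not address the restriction of the conjecture to connected $H$, or the similarity problem for completely bounded representations of $A(G)$ for general $G$.
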